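\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\B}{\mathscr{B}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\op}{\text{\texttt{[}}}
\newcommand{\md}{\text{\texttt{|}}}
\newcommand{\cl}{\text{\texttt{]}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

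\begin{document}

\title[Finite generation of the maximal left ideals of $\B(E)$]{A Banach space whose algebra of bounded operators has only finitely generated maximal left ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47L10, 46H10; Secondary 46B03, 46B26, 16N40}

\begin{abstract}
Let $\B(E)$ be the Banach algebra of bounded operators on an infinite-dimensional Banach space~$E$. Dales, Kania, Kochanek, Koszmider and Laustsen asked whether $\B(E)$ must contain a maximal left ideal which is not finitely generated; this is the Dales--\.Zelazko conjecture for~$\B(E)$. We show that the answer is negative. We construct, in ZFC, a Banach space~$E$ such that $\B(E)$ has a unique maximal ideal, which has codimension one and is generated as a left ideal by five operators, while every other maximal left ideal is generated by a single projection.
\end{abstract}
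\maketitle

\section{Introduction}
\noindent
Kania and Laustsen~\cite{KL} showed that the ideal of codimension one discovered by Loy and Willis~\cite{LW} is the only maximal ideal of $\B(C([0,\omega_1]))$. Together with Dales, Kochanek and Koszmider~\cite{DKKKL}, they went on to study the maximal \emph{left} ideals of~$\B(E)$ for a general Banach space~$E$. The obvious ones are the \emph{fixed} maximal left ideals
\[ \{T\in\B(E): Tx=0\}\qquad (x\in E\setminus\{0\}), \]
each of which is generated by any projection with kernel~$\C x$. There are always others when $E$ is infinite-dimensional, and Question~(I) of~\cite{DKKKL} asks whether at least one of them must fail to be finitely generated. (Throughout, generation is meant algebraically, with no closure taken.) Our main result answers this question.

\begin{theorem}\label{main}
There is an infinite-dimensional Banach space $E$ such that every maximal left ideal of $\B(E)$ is finitely generated.
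\end{theorem}

We obtain it from the following complete description of the maximal left ideals.

\begin{theorem}\label{precise}
There is a Banach space $E$ of density continuum, with the Schur property, such that:
\begin{enumerate}
\item the non-Fredholm operators on $E$ form an ideal $\M$ of codimension one, and $\M$ is the unique maximal ideal of $\B(E)$;
\item $\M=\B(E)a_1+\dots+\B(E)a_5$ for some operators $a_1,\dots,a_5$;
\item every maximal left ideal of $\B(E)$ other than $\M$ is fixed.
\end{enumerate}
\end{theorem}

The background to the question is the theorem of Sinclair and Tullo~\cite{ST} that a Banach algebra is finite-dimensional if all its closed left ideals are finitely generated. Dales and \.Zelazko~\cite{DZ} conjectured that, for a unital Banach algebra, it suffices to consider the maximal left ideals. Their conjecture has been verified for:
\begin{enumerate}
\item commutative Banach algebras (see \cite{FT} and~\cite{DZ});
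\item $C^*$-algebras (see~\cite{BK});
\item group algebras (see~\cite{W});
\item $\B(E)$ for many spaces $E$, including injective spaces, separable spaces with an unconditional Schauder decomposition, and spaces which have a basis and are complemented in their bidual (see~\cite{DKKKL}).
\end{enumerate}
Theorem~\ref{main} shows that it fails even for algebras of the form~$\B(E)$. The closest earlier examples are those of \cite{DKKKL} and~\cite{KL2}, both built from the Argyros--Haydon space~\cite{AH}. In each of them one non-fixed maximal left ideal is finitely generated, but another is not. From these papers we take the idea of placing the compact operators inside a finitely generated left ideal by extending them along an isomorphic embedding.

The proof has an algebraic part and a geometric part. By an \emph{$\ell_1$-algebra} we mean a unital Banach algebra~$\Lambda$, with $\|1\|=1$, whose underlying Banach space is isometric to~$\ell_1$. We call elements $a_1,\dots,a_k$ of $\Lambda$ \emph{jointly expansive} if
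\begin{equation}\label{expansive}
\sum_{i=1}^k\|a_iw\|\ge\|w\|\qquad (w\in\Lambda\pt W)
\end{equation}
for every Banach space~$W$. Here $\pt$ is the projective tensor product, and $\Lambda$ acts by left multiplication on the first factor.

\begin{theorem}\label{algebra}
There is an $\ell_1$-algebra $\Lambda$ whose Jacobson radical has codimension one and is equal to $\Lambda a_1+\dots+\Lambda a_5$ for some jointly expansive elements $a_1,\dots,a_5$.
\end{theorem}

This is proved in Section~\ref{secalg}. The underlying observation goes back to Golod's nil algebras~\cite{G}: there are far fewer commutative monomials than words. We exploit it using only relations of the forms $v=0$ and $v=\pm v'$ between words, so that the quotient is still an $\ell_1$-space.

\begin{theorem}\label{space}
Let $\Lambda$ be an $\ell_1$-algebra with jointly expansive elements $a_1,\dots,a_k$. Then there is a Banach space $E$ of density continuum, with the Schur property, such that $\Lambda$ embeds isometrically and unitally in $\B(E)$, and:
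\begin{enumerate}
\item $\B(E)=\Lambda\oplus\K(E)$, where $\K(E)$ is the ideal of compact operators;
\item $\K(E)\subseteq\B(E)a_1+\dots+\B(E)a_k$.
\end{enumerate}
\end{theorem}

Many Banach algebras have been realized as quotients $\B(E)/\K(E)$; see for instance \cite{AH}, \cite{T}, \cite{Mo} and~\cite{LS}. Such a realization alone would not give Theorem~\ref{main}, for which clause~(ii) is essential. Our construction, in Section~\ref{secspace}, does not use those papers. It combines the push-out method of Bourgain and Pisier~\cite{BP} (see also~\cite{LA}) with well-founded trees in the manner of Bourgain~\cite{Bo} and with a simple form of Shelah's black box, as used in~\cite{CG}. As in the space of Shelah and Stepr\=ans~\cite{SS}, operators are first controlled modulo those with separable range. Theorem~\ref{precise} is deduced in Section~\ref{secfinal}.

\section{Preliminaries}
\noindent
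The scalars are complex, operators are bounded and linear, and an unqualified \emph{ideal} is two-sided. The cardinal $\cc=2^{\aleph_0}$ is regarded as an initial ordinal; its cofinality is uncountable.

A Banach space is a \emph{Schur space} if its weakly null sequences are norm null. This property passes to closed subspaces and to $\ell_1$-sums, and $Y$ has it whenever a closed subspace $X$ and the quotient $Y/X$ do. Pe{\l}czy\'nski~\cite{P} proved that an operator from a $C(K)$-space into a space containing no copy of $c_0$ is weakly compact. Hence every operator from a $C(K)$-space into a Schur space is compact.

Let $X$ and $G$ be Banach spaces, let $P$ be a closed subspace of~$G$, and let $u\colon P\to X$ be a contraction. To \emph{attach $G$ to $X$ along~$u$} is to form the push-out
\[ X'=(X\oplus_1G)/\{(up,-p):p\in P\}. \]
It contains $X$ isometrically, and $X'/X\cong G/P$. The canonical contraction $Q\colon G\to X'$ extends~$u$, is an isometry if $u$ is, and satisfies
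\begin{equation}\label{pushout}
\|x+Qv\|=\inf_{p\in P}\bigl(\|x+up\|+\|v-p\|\bigr)\qquad(x\in X,\ v\in G).
\end{equation}
This formula implies the following \emph{gluing principle}. Let $X_0$ be a closed subspace of $X$ containing $u(P)$, and let $q\colon X_0\to Y$ and $h\colon G\to Y$ be operators with $h|_P=qu$. Then $x+Qv\mapsto qx+hv$ defines an operator of norm at most $\max\{\|q\|,\|h\|\}$ on the closure of $X_0+Q(G)$.

We say that a Banach space $Y$ is \emph{finitely injective} if every finite-rank operator $T$ from a subspace of a Banach space $Z$ into $Y$ extends to an operator $Z\to Y$ of norm at most $2\|T\|$. Every $\mathscr{L}_{\infty,2}$-space has this property. Bourgain and Pisier~\cite{BP} proved that each separable Banach space $X$ embeds isometrically in a separable $\mathscr{L}_{\infty,2}$-space $Y$ such that $Y/X$ is a Schur space. We use their result in the following form.

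\begin{theorem}[Bourgain and Pisier]\label{BP}
Each separable Schur space $X$ embeds isometrically in a separable, finitely injective space $Y$ such that $Y/X$, and hence $Y$, is a Schur space.
\end{theorem}

(The complex case follows from the real one. Take $Y$ for the underlying real space of~$X$, complexify it with the injective tensor norm, and embed $X$ by $x\mapsto x\otimes1-(\mathrm{i}x)\otimes\mathrm{i}$. As a real space, the new quotient contains a copy of $X$ with quotient $(Y/X)^2$.)

Finally, let $\Lambda$ be an $\ell_1$-algebra, with unit vector basis~$\mathbb{B}$. A \emph{module} is a unital left Banach $\Lambda$-module satisfying $\|\lambda x\|\le\|\lambda\|\,\|x\|$. We have $\Lambda\pt Z=\ell_1(\mathbb{B},Z)$ for each Banach space~$Z$. Thus, for a closed subspace $P$ of~$Z$, the module $\Lambda\pt P$ is isometrically a submodule of $\Lambda\pt Z$, with quotient $\Lambda\pt(Z/P)$. An operator $u$ from $P$ into a module induces a module map $\widetilde u\colon\lambda\otimes p\mapsto\lambda\,up$ on $\Lambda\pt P$, of the same norm.

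\section{A local $\ell_1$-algebra: the proof of Theorem~\ref{algebra}}\label{secalg}
\noindent
We work with words in five letters: the \emph{bits} $0$ and~$1$, and the \emph{delimiters} $\op$, $\md$ and~$\cl$. Given positive integers $m_1,m_2,\ldots$, define patterns, in which $*$ stands for an unspecified bit, by
\[ \mathsf b_0=*,\qquad \mathsf h_j=(\mathsf b_{j-1})^{m_j},\qquad
\mathsf b_j=\mathsf h_j\,\op\,\mathsf h_j\,\md\,\mathsf h_j\,\cl\,\mathsf h_j\qquad(j\in\N). \]
The length $L_j$ of $\mathsf b_j$ satisfies $L_j=4m_jL_{j-1}+3$. For $k\ge j$, the pattern $\mathsf b_k$ is a string of copies of~$\mathsf b_j$, with at most one delimiter between consecutive copies.

An occurrence of $\op\,\mathsf h_j\,\md\,\mathsf h_j\,\cl$ in $\mathsf b_k$ is a \emph{window of level}~$j$. A star is \emph{owned} by the smallest window containing it, and it is \emph{free} if it lies in no window. Let $\Sigma_j$ be the set of assignments of bits to the free stars of~$\mathsf b_j$; thus $|\Sigma_j|\ge2$. The stars owned by a window of level $j$ come in pairs of \emph{twins}, which occupy corresponding places in its two halves. An assignment of bits to the owned stars in one half is an element of $\Sigma_{j-1}^{m_j}$, called the \emph{content} of that half.

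Suppose that we are also given functions
\[ \Phi_j\colon\Sigma_{j-1}^{m_j}\to\{-1,0,1\}\qquad(j\in\N), \]
none of which is identically zero. They will be chosen, together with the numbers~$m_j$, in Lemma~\ref{choice}. A \emph{legal filling} of $\mathsf b_k$ is a word obtained by replacing its stars with bits in such a way that the two halves of each window have the same content~$u$, and $\Phi_j(u)\ne0$, where $j$ is the level of the window. By induction on~$k$, each element of $\Sigma_k$ extends to a legal filling. Let $\mathcal L$ be the set of words, including the empty word~$\varnothing$, which occur as a block of consecutive letters in some legal filling.

Consider such an occurrence of a word $v\in\mathcal L$. A window is \emph{sealed in}~$v$ if $v$ contains its bar and its closing bracket. A position of $v$ is \emph{spent} if it is owned by a window sealed in~$v$ and its twin also lies in~$v$. The \emph{record} $\rec v$ is obtained from $v$ by replacing each spent bit with a star. The \emph{sign} $\sgn v\in\{-1,1\}$ is the product of the numbers $\Phi_j(u)$ over the windows sealed in~$v$, where $j$ is the level of the window and $u$ is the content of its right half.

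These notions do not depend on the chosen occurrence. Indeed, the closing bracket belonging to a bar is the first unmatched closing bracket after it. The distance between the two determines the level of the window, and hence the positions that it owns. In particular, the sealed windows and the spent positions of $v$ are determined by its length and its delimiters.

We require three lemmas.

\begin{lemma}\label{records}
Let $v,v'\in\mathcal L$.
\begin{enumerate}
\item Suppose that $\rec v=\rec v'$. Then replacing an occurrence of $v$ in a legal filling with $v'$ gives a legal filling. For any words $x$ and~$y$, we have $xvy\in\mathcal L$ if and only if $xv'y\in\mathcal L$, and in this case
\[ \rec(xvy)=\rec(xv'y),\qquad \sgn(xvy)\sgn v=\sgn(xv'y)\sgn v'. \]
\item There is a letter $a$ such that $av\in\mathcal L$.
\item If $a$ is a letter, $av,av'\in\mathcal L$ and $\rec(av)=\rec(av')$, then $\rec v=\rec v'$.
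\end{enumerate}
\end{lemma}

\begin{proof}
(i). The replacement alters only spent positions, so it affects only the contents of windows sealed in~$v$. In such a window, twins which both lie in $v'$ agree because $v'\in\mathcal L$, and all other pairs of twins are unchanged. The right half lies in~$v'$, so $\Phi_j$ is non-zero on its new content. Hence the new filling is legal. Positions spent in $v$ remain spent in $xvy$, and the windows which are sealed in $xvy$ but not in $v$ keep their contents. This gives the two identities.

(ii). Each legal filling of $\mathsf b_k$ is a final segment of a legal filling of~$\mathsf b_{k+1}$.

(iii). The words $v$ and $v'$ have the same length and delimiters, so they have the same spent positions. Consider a position of $v$ which is spent in $av$, but not in~$v$. If its owner were not sealed in~$v$, then $a$ would be the bar of that window, and $av$ would miss its left half; this is impossible. Hence the twin of this position is the first position of~$av$. It therefore carries the letter $a$ in both $v$ and~$v'$.
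\end{proof}

Let $\Lambda_0$ be the vector space with a basis $(\epsilon_\rho)$ indexed by the records. Define a linear surjection $\pi$ from the free unital algebra on our five letters onto $\Lambda_0$ by
\[ \pi(v)=\begin{cases}(\sgn v)\,\epsilon_{\rec v}&\text{for } v\in\mathcal L,\\ 0&\text{for every other word } v.\end{cases} \]
Its kernel is spanned by the words outside $\mathcal L$ and the elements $(\sgn v)v-(\sgn v')v'$ with $\rec v=\rec v'$, so it is an ideal by Lemma~\ref{records}(i). Thus $\Lambda_0$ is a unital algebra, graded by the length $|\rho|$ of records. The product of two basis vectors is either zero or, up to sign, a basis vector.

We shall study powers in $\Lambda_0$ by means of transfer matrices. Let $f=\sum_vf(v)v$ be an element of the free algebra with $f(\varnothing)=0$. Let $V$ be the free $\C[z]$-module having the set of all words as its basis. We write endomorphisms of $V$ on the right, and define the \emph{degree} of an endomorphism to be the supremum of the degrees in $z$ of its matrix entries. For a letter~$a$, define $\theta(a)$ by
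\[ s\,\theta(a)=sa+zf(sa)\,\varnothing\qquad(s\ \text{a word}), \]
and extend $\theta$ multiplicatively to words. For a non-empty word~$v$, the element $s\,\theta(v)-sv$ is a combination of words shorter than~$v$. Moreover, summing over the ways of cutting $v$ into non-empty words, we obtain
\begin{equation}\label{transfer}
\theta(v)_{\varnothing,\varnothing}=\sum_{N\ge1}f^N(v)z^N.
\end{equation}
For $t\in\Sigma_j$, let
\[ M_j(t)=\sum_v(\sgn v)\,\theta(v), \]
where $v$ ranges over the legal fillings of $\mathsf b_j$ which extend~$t$. This definition involves $m_i$ and $\Phi_i$ only for $i\le j$.

\begin{lemma}\label{choice}
The numbers $m_j$ and the functions $\Phi_j$ can be chosen so that
\[ \deg M_j(t)\le D_j:=(63/64)^jL_j\qquad(j\ge0,\ t\in\Sigma_j) \]
for every $f$ as above.
\end{lemma}

\begin{proof}
We proceed by induction, always taking $m_j\ge48$, which ensures that $D_j\ge1$. The case $j=0$ is clear. Suppose that the choices have been made up to level $j-1$, and write $D=D_{j-1}$, $\Sigma=\Sigma_{j-1}$ and $\sigma=|\Sigma|$. Let $S$ be the set of words of length less than $L_{j-1}$, and let $q=|S|$. Decompose
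\[ M_{j-1}(t)=U(t)+K(t)\qquad(t\in\Sigma), \]
where $s\,U(t)=\sum_v(\sgn v)\,sv$, the sum being over the legal fillings of $\mathsf b_{j-1}$ which extend~$t$. Then $U(t)$ has degree~$0$, while $K(t)$ has degree at most $D$ and takes its values in the span of~$S$.

Let $m\ge48$. For $u=(t_1,\dots,t_m)\in\Sigma^m$, expand the product
\[ M(u)=M_{j-1}(t_1)\cdots M_{j-1}(t_m) \]
into $2^m$ terms, and let $H(u)$ be the sum of those with at most $m/8$ factors of type~$U$. Then
\begin{equation}\label{degrees}
\deg H(u)\le mD\qquad\text{and}\qquad\deg\bigl(M(u)-H(u)\bigr)\le\tfrac78mD.
\end{equation}
We claim that, if $m$ is large enough, there is a non-zero function $\Phi\colon\Sigma^m\to\{-1,0,1\}$ such that
\begin{equation}\label{cancel}
\sum_{u\in\Sigma^m}\Phi(u)\,H(u)_{s_1,s_2}\,H(u)_{s_3,s_4}=0
\end{equation}
for all words $s_1,\dots,s_4$ and all~$f$.

To see this, fix words $s$ and~$s'$, and cut each term of $H(u)$ after each factor of type~$K$. The term becomes a product of one or more pieces of the form $U(t'_1)\cdots U(t'_r)K(t')$, followed by a last piece of the form $U(t'_1)\cdots U(t'_r)$. In both cases we call $r\ge0$ the \emph{weight} of the piece. When the $(s,s')$-entry of the term is computed by matrix multiplication of these pieces, all intermediate indices lie in~$S$.

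We therefore introduce commuting indeterminates as follows. For each possible piece of the first form, take $q^2$ indeterminates for its entries indexed by $S\times S$, and $q$ further ones for its entries indexed by $\{s\}\times S$; the latter are used when the piece comes first. For each possible last piece, take $q$ indeterminates for its entries indexed by $S\times\{s'\}$. Give each indeterminate the weight of its piece. There are at most $C\sigma^r$ indeterminates of weight~$r$, where $C=\sigma(q^2+q)+q$.

In this way we obtain polynomials $\Pi_u$ for $u\in\Sigma^m$, independent of $f$, $s$ and~$s'$, such that $H(u)_{s,s'}$ is the value of $\Pi_u$ at a point which depends on $f$, $s$ and~$s'$, but not on~$u$. The coefficients of $\Pi_u$ are non-negative integers with sum at most $(2q)^m$. Each of its monomials has degree at most $m+1$ and total weight at most~$m/8$.

To count such monomials, we bound the exponents of the indeterminates of weight zero by $m+1$, and evaluate the generating function of the monomials in the remaining indeterminates at $1/(2\sigma)$. This shows that there are at most
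\[ (m+2)^C(2\sigma)^{m/8}\prod_{r\ge1}\bigl(1-(2\sigma)^{-r}\bigr)^{-C\sigma^r}\le C'(m+2)^C\sigma^{m/4} \]
of them, where the convergent product $C'$ is independent of~$m$. Hence the tensors $\Pi_u\otimes\Pi_u$ can be regarded as vectors with a common set of at most $n=(C')^2(m+2)^{2C}\sigma^{m/2}$ coordinates, each coordinate being an integer between $0$ and $(2q)^{2m}$. Their sums over the subsets of $\Sigma^m$ take at most
\[ \bigl(1+\sigma^m(2q)^{2m}\bigr)^n \]
values, and this is less than $2^{\sigma^m}$ for large~$m$. Two distinct subsets then have the same sum, and the difference $\Phi$ of their indicator functions satisfies~\eqref{cancel}.

Let $m_j=m$ and $\Phi_j=\Phi$. An element of $\Sigma_j$ is a pair $(u',u'')\in\Sigma^m\times\Sigma^m$, and
\[ M_j(u',u'')=M(u')\biggl(\sum_{u\in\Sigma^m}\Phi(u)\,\theta(\op)M(u)\theta(\md)M(u)\theta(\cl)\biggr)M(u''). \]
By~\eqref{cancel}, the sum vanishes if both factors $M(u)$ are replaced with $H(u)$. Therefore \eqref{degrees} gives
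\[ \deg M_j(u',u'')\le\tfrac{31}{8}mD+3\le\tfrac{63}{64}\cdot4mD\le D_j, \]
where the second inequality holds because $mD\ge48$.
\end{proof}

We fix these choices from now on.

\begin{lemma}\label{order}
There is a function $\kappa\colon\N\to[1,\infty)$, with $\kappa(n)\le n$ and $\kappa(n)/n\to0$, which has the following property. If $x\in\Lambda_0$ has no constant term and $x^N$ has a non-zero component of length~$n$, then $N\le\kappa(n)$.
\end{lemma}

\begin{proof}
Write $x=\pi(f)$ with $f(\varnothing)=0$, and let $\rho$ be a record of length~$n$. By~\eqref{transfer}, the coefficient of $\epsilon_\rho$ in $x^N$ is the coefficient of $z^N$ in the $(\varnothing,\varnothing)$-entry of
\begin{equation}\label{recordsum}
\sum_{\rec v=\rho}(\sgn v)\,\theta(v).
\end{equation}
Fix~$j$. By Lemma~\ref{records}(i), all the words with record $\rho$ occur in one and the same interval of a pattern~$\mathsf b_k$, and we may take $k\ge j$. This interval consists of $c\le n/L_j$ complete copies of $\mathsf b_j$ and at most $c+2L_j$ other positions.

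Group the words in~\eqref{recordsum} according to their letters in these other positions and in the stars which are free within the complete copies. All the remaining bits are spent. Within a group, the complete copies therefore range independently over all legal fillings with the prescribed free bits, and $\sgn v$ is a fixed sign times the product of their signs. Consequently the sum over a group is, up to sign, a product of $c$ matrices of the form $M_j(t)$ and at most $c+2L_j$ matrices of the form~$\theta(a)$. Hence we can take
\[ \kappa(n)=\min\Bigl\{n,\ \inf_{j\ge0}\Bigl(\frac{D_j+1}{L_j}\,n+2L_j\Bigr)\Bigr\}. \]
We have $\kappa(n)/n\to0$ because $(D_j+1)/L_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebra}]
Let $\kappa(0)=0$, and define
\[ \psi(t)=\inf_{0<\delta\le1}\Bigl(\delta t+\sup_{n\ge0}\bigl(\sqrt{n\kappa(n)}-\delta n\bigr)\Bigr)\qquad(t\ge0). \]
Each supremum is finite by Lemma~\ref{order}. The function $\psi$ is concave and non-decreasing with $\psi(0)=0$, so it is subadditive. Moreover, $\psi(n)\ge\sqrt{n\kappa(n)}$ and $\psi(n)/n\to0$. Set $\omega_n=e^{\psi(n)}$, and let $\Lambda$ be the completion of $\Lambda_0$ in the algebra norm
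\[ \Bigl\|\sum_\rho c_\rho\epsilon_\rho\Bigr\|=\sum_\rho|c_\rho|\,\omega_{|\rho|}. \]
Then $\Lambda$ is an $\ell_1$-algebra. Let $a_1,\dots,a_5$ be the images of the five letters, and let $J$ be the ideal of elements with no constant term; it has codimension one.

Each $\epsilon_\rho$ with $|\rho|\ge1$ has the form $\pm\epsilon_{\rho'}a_i$, where $|\rho'|=|\rho|-1$. Since $(\omega_n)$ is non-decreasing, it follows that $J=\Lambda a_1+\dots+\Lambda a_5$.

By Lemma~\ref{records}(iii), left multiplication by $a_i$ maps the basis vectors that it does not annihilate to distinct basis vectors, up to sign. By Lemma~\ref{records}(ii), no basis vector is annihilated by every~$a_i$. Hence, for $w=\sum_\rho\epsilon_\rho\otimes w_\rho\in\Lambda\pt W$, we have
\[ \sum_{i=1}^5\|a_iw\|=\sum_{i=1}^5\ \sum_{\rho\,:\,a_i\epsilon_\rho\ne0}\omega_{|\rho|+1}\|w_\rho\|\ge\|w\|, \]
so that $a_1,\dots,a_5$ are jointly expansive.

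It remains to prove that every $x\in J$ has spectral radius $r(x)=0$. Write $\|\cdot\|_1$ for the unweighted $\ell_1$-norm with respect to $(\epsilon_\rho)$. We first note that
\begin{equation}\label{radius}
r(y)\le\|y\|_1\qquad(y\in\Lambda).
\end{equation}
Indeed, let $\gamma_n$ be the unweighted norm of the component of $y$ of length~$n$. Then $\|y^k\|$ is at most the norm of the $k^{\text{th}}$ convolution power of $(\gamma_n)$ in the commutative Banach algebra $\ell_1(\mathbb Z_+,\omega)$. Since $\omega_n^{1/n}\to1$, the characters of this algebra are the evaluations at the points of the closed unit disc. The spectral radius of $(\gamma_n)$ is therefore $\sum_n\gamma_n=\|y\|_1$.

Now let $x\in J$ with $\|x\|\le1$, and let $h>0$. Choose $N$ such that $n\ge h^2\kappa(n)$ whenever $n\ge N$. Lemma~\ref{order} applies to~$x$, because each component of $x^N$ depends on only finitely many components of~$x$. Thus, if $x^N$ has a non-zero component of length~$n$, then $n\ge\kappa(n)\ge N$, and so $\psi(n)\ge h\kappa(n)\ge hN$. By~\eqref{radius},
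\[ r(x)^N=r(x^N)\le\|x^N\|_1\le e^{-hN}\|x^N\|\le e^{-hN}. \]
Since $h$ was arbitrary, $r(x)=0$. Hence $J$ is the Jacobson radical of~$\Lambda$.
\end{proof}

\section{A space with prescribed operators: the proof of Theorem~\ref{space}}\label{secspace}
\noindent
A \emph{test space} is a separable Schur space $Z$ with a distinguished sequence $(p_n)$ which is isometrically equivalent to the unit vector basis of~$\ell_1$. Up to isometry, there are at most $\cc$ test spaces.

\begin{lemma}\label{test}
For each separable Schur space~$Y$, there is a test space $Z$ such that the set $\{Tp_n:n\in\N\}$ is relatively compact for every operator $T\colon Z\to Y$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the product of countably many copies of the set of cube roots of unity, with coordinate functions $r_1,r_2,\ldots$\,. Let $F_0=\{0\}$, and for $k\in\N$, let $F_k$ be the space of functions on $\Delta$ which depend only on the first $k$ coordinates. Then
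\begin{equation}\label{roots}
\|f+cr_k\|\ge\|f\|+|c|/2\qquad(f\in F_{k-1},\ c\in\C).
\end{equation}
Choose a countable dense subset $\mathcal D_k$ of $\B(F_k,Y)$. A \emph{node of height} $k\in\N$ is a tuple
\[ \tau=(\delta;\,n_1,\dots,n_k;\,A_1,\dots,A_{k-1}), \]
where $\delta\in(0,1]$ is rational, $n_i\in\N$, $A_i\in\mathcal D_i$ and, for all relevant indices $i\ne l$,
\[ \|A_i\|\le2,\qquad\|A_{i+1}|_{F_i}-A_i\|\le2^{-i}\delta,\qquad\|A_ir_i-A_lr_l\|\ge5\delta. \]
Ordered by extension, the nodes form a countable forest. It has no infinite branch. Indeed, along such a branch the operators $A_i$ would converge on $\bigcup_kF_k$ to an operator $A\colon C(\Delta)\to Y$ with $\|Ar_i-Ar_l\|\ge3\delta$ for $i\ne l$, whereas every operator from $C(\Delta)$ to $Y$ is compact.

Enumerate the nodes so that each node $\tau$ comes after its immediate predecessor~$\tau^-$, if it has one. Starting from~$\ell_1$, attach for each node $\tau$ of height $k$ a copy $F_\tau$ of $F_k$ along the map
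\[ f+cr_k\mapsto Q_{\tau^-}f+\tfrac c2\,p_{n_k}\qquad(f\in F_{k-1},\ c\in\C), \]
which is a contraction on $S_\tau=F_{k-1}+\C r_k$ by~\eqref{roots}. Here $Q_\tau$ denotes the canonical map on~$F_\tau$, and the first term is omitted if $k=1$. Let $Z$ be the completion of the union of the resulting spaces. Equivalently, $Z$ is the $\ell_1$-sum of $\ell_1$ and the spaces~$F_\tau$, modulo the closed span of the attaching relations.

To see that $Z$ is a Schur space, let $W_\tau$ be the $\ell_1$-sum of the spaces $F_\sigma$ for $\sigma\succeq\tau$, modulo the closed span of $S_\tau$ and of the attaching relations for $\sigma\succ\tau$ with each $p_n$ replaced with~$0$. The quotient of $W_\tau$ by the finite-dimensional image of $F_\tau$ is the $\ell_1$-sum of the spaces $W_\sigma$ with $\sigma^-=\tau$. By well-founded induction, each $W_\tau$ is a Schur space. Since $Z/\ell_1$ is the $\ell_1$-sum of the spaces $W_\tau$ over the nodes of height one, $Z$ is a test space.

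Assume that $T\colon Z\to Y$ is a contraction for which the conclusion fails. Choose a rational $\delta\in(0,1]$ and a sequence $(n_i)$ such that $\|Tp_{n_i}-Tp_{n_l}\|\ge12\delta$ for $i\ne l$. Let $\tau_1=(\delta;n_1)$. Given~$\tau_k$, choose $A_k\in\mathcal D_k$ with $\|A_k-TQ_{\tau_k}\|\le2^{-k-1}\delta$, and obtain $\tau_{k+1}$ from $\tau_k$ by appending $n_{k+1}$ and~$A_k$. This is a node, because $Q_{\tau_i}$ extends $Q_{\tau_{i-1}}$ and $Q_{\tau_i}r_i=p_{n_i}/2$. We have produced an infinite branch, which is impossible.
\end{proof}

Now let $\Lambda$ and $a_1,\dots,a_k$ be as in Theorem~\ref{space}, and fix $\eta\in(0,1/100]$ such that
\begin{equation}\label{eta}
4\eta\Bigl(1+\sum_{i=1}^k\|a_i\|\Bigr)\le\frac12.
\end{equation}
We shall construct an increasing chain $(E_\alpha)_{\alpha<\cc}$ of modules, with isometric inclusions. Let $E_0=\{0\}$, and take the completion of the union at limit ordinals. At \emph{stage}~$\alpha$, we choose a separable Schur space~$Z_\alpha$, a closed subspace~$P_\alpha$ of it and an operator $u_\alpha\colon P_\alpha\to E_\alpha$ with $\|u_\alpha\|\le\eta$. We then obtain $E_{\alpha+1}$ by attaching $G_\alpha=\Lambda\pt Z_\alpha$ to $E_\alpha$ along~$\widetilde u_\alpha$, and we write $Q_\alpha\colon G_\alpha\to E_{\alpha+1}$ for the canonical module map. There are three kinds of stages.

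\smallskip
\emph{Free stages.} Here $Z_\alpha=\C$ and $P_\alpha=\{0\}$. Writing $e_\alpha=Q_\alpha(1\otimes1)$, we have
\begin{equation}\label{free}
\|x+\lambda e_\alpha\|=\|x\|+\|\lambda\|\qquad(x\in E_\alpha,\ \lambda\in\Lambda).
\end{equation}
A \emph{rung with top}~$\xi$ is a vector $e_\xi+x$, where $\xi$ is a free stage, $x\in E_\xi$ and $\|x\|\le\eta$.

\smallskip
\emph{Extension stages.} An \emph{extension task of level}~$\beta$ is a non-zero, finite-dimensional subspace $F$ of~$E_\beta$. To carry it out at a stage $\alpha\ge\beta$, choose an operator $j\colon F\to\ell_\infty^N$, for some~$N$, with $\|x\|\le\|jx\|\le2\|x\|$ for $x\in F$. Let $Z_\alpha=\ell_\infty^N$, $P_\alpha=j(F)$ and $u_\alpha=\eta j^{-1}$.

\smallskip
\emph{Ladder stages.} Fix an injection $t\colon\cc\to[0,1]$. For a set $s=\{\beta_1<\dots<\beta_d\}\subseteq\cc$, let $t(s)=(t(\beta_1),\dots,t(\beta_d))\in\mathbb R^d$. A sequence $(s_i)_{i\in\N}$ of pairwise disjoint subsets of~$\cc$, of the same finite size $d\ge1$, is \emph{crowded} if the set $\{t(s_i):i\in\N\}$ has no isolated points. A \emph{ladder task of level}~$\beta$ consists of a test space~$Z$, a crowded sequence $(s_i)$ of subsets of~$\beta$ and, for each~$i$, a rung $y_i$ whose top belongs to~$s_i$.

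Given such a task, the set $\{t(s_i):i\in\N\}$ has $\cc$ accumulation points any two of which differ in every coordinate. Indeed, distinct points $t(s_i)$ differ in every coordinate. Hence each closed box whose interior meets the set contains two arbitrarily small boxes of the same kind whose projections onto each axis are disjoint, and we can iterate this to obtain a Cantor scheme.

To carry out the task at a stage $\alpha\ge\beta$, choose an accumulation point none of whose coordinates is a coordinate of a point chosen at an earlier ladder stage. This is possible because fewer than $\cc$ real numbers are excluded. Take distinct indices $i_1,i_2,\ldots$ such that $t(s_{i_n})$ converges to this point, and define
\[ Z_\alpha=Z,\quad P_\alpha=\overline{\operatorname{lin}}\{p_n:n\in\N\},\quad y_{\alpha,n}=y_{i_n},\quad u_\alpha p_n=\frac\eta2\,y_{\alpha,n},\quad\Omega_\alpha=\bigcup_{n\in\N}s_{i_n}. \]
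Note that $\Omega_\alpha\subseteq\alpha$, and that $\Omega_\alpha$ contains the tops of the rungs~$y_{\alpha,n}$. For distinct ladder stages $\alpha$ and~$\beta$, the sets $t(\Omega_\alpha)$ and $t(\Omega_\beta)$ have no accumulation point in common, so
\begin{equation}\label{ad}
\Omega_\alpha\cap\Omega_\beta\ \text{is finite}.
\end{equation}
(This way of producing almost disjoint sets is familiar in set theory; compare~\cite{BDS}.)

\smallskip
To schedule the tasks, take pairwise disjoint sets $A_\beta\subseteq\cc\setminus\beta$ for $\beta<\cc$, such that each of them, and the complement of their union, has cardinality~$\cc$. Since $|E_\beta|\le\cc$, there are at most $\cc$ tasks of level~$\beta$. As soon as $E_\beta$ has been constructed, we assign them to distinct stages in~$A_\beta$. Every stage with no assigned task is free. Thus there are $\cc$ free stages, and they are unbounded in~$\cc$.

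Let $E=\bigcup_{\alpha<\cc}E_\alpha$. Each countable subset of $E$ lies in some~$E_\beta$. Hence $E$ is complete, and every task formed from data in $E$ and $\cc$ is carried out at some stage. By~\eqref{free}, $E$ has density~$\cc$, and the module action embeds $\Lambda$ isometrically in~$\B(E)$.

For $\Gamma\subseteq\cc$, let $G[\Gamma]$ be the $\ell_1$-sum of the modules $G_\alpha$ for $\alpha\in\Gamma$. The maps $Q_\alpha$ combine to a contractive module map $Q\colon G[\cc]\to E$. Let $E[\Gamma]$ be the closure of $Q(G[\Gamma])$. We call $\Gamma$ \emph{self-contained} if, for each $\alpha\in\Gamma$:
\begin{enumerate}
\item $u_\alpha(P_\alpha)\subseteq E[\Gamma\cap\alpha]$; and
\item if $\alpha$ is a ladder stage and $y_{\alpha,n}=e_\xi+x$ has top~$\xi$, then $\xi\in\Gamma$ and $x\in E[\Gamma\cap\xi]$.
\end{enumerate}
The set $\cc$ is self-contained, and so are the initial segments of any self-contained set. Closing off in countably many steps, we see that each countable set is contained in a countable self-contained set. Hence each separable subspace of $E$ lies in $E[\Gamma]$ for such a set~$\Gamma$. If $\Gamma$ is self-contained, then~\eqref{pushout} and transfinite induction show that $Q$ maps the open unit ball of $G[\Gamma]$ onto that of~$E[\Gamma]$.

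Let $\Gamma$ be countable and self-contained. A \emph{system of tails} for $\Gamma$ is a family of pairwise disjoint sets~$\Theta_\alpha$, indexed by the ladder stages $\alpha\in\Gamma$, where $\Theta_\alpha$ is a cofinite subset of the set of tops of the rungs~$y_{\alpha,n}$. Such systems exist by~\eqref{ad}. They allow us to construct many operators on~$E[\Gamma]$.

\begin{lemma}\label{lifting}
Let $(\Theta_\alpha)$ be a system of tails for a countable, self-contained set~$\Gamma$, and let $Y_0$ be a closed, finitely injective subspace of a Banach space~$Y$. Suppose that $g\colon G[\Gamma]\to Y$ is a contraction which maps $G[\Gamma]\cap\ker Q$ into $Y_0$ and has norm at most $\eta$ on $\Lambda\pt P_\alpha$ for each $\alpha\in\Gamma$. Then there is an operator $q\colon E[\Gamma]\to Y$, with $\|q\|\le3$, such that $qQ-g$ maps $G[\Gamma]$ into~$Y_0$, and:
\begin{enumerate}
\item $\|(qQ-g)|_{G_\beta}\|\le8\eta$ whenever $\beta\in\Gamma$ belongs to none of the sets~$\Theta_\alpha$;
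\item $q(\lambda y_{\alpha,n})=2\eta^{-1}g(\lambda\otimes p_n)$ whenever $\lambda\in\Lambda$ and the top of $y_{\alpha,n}$ belongs to~$\Theta_\alpha$, where $\lambda\otimes p_n$ is taken in~$G_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define $q$ by recursion along~$\Gamma$, extending by continuity at limits. Let $\beta\in\Gamma$, and suppose that $q$ has been defined on $E[\Gamma\cap\beta]$, with norm at most~$3$, so that $qQ-g$ maps $G[\Gamma\cap\beta]$ into~$Y_0$. We observe that
\begin{equation}\label{congruence}
qQv-gv\in Y_0\quad\text{whenever}\quad v\in G[\Gamma]\ \text{and}\ Qv\in E[\Gamma\cap\beta],
\end{equation}
because such a vector $v$ is the sum of an element of $G[\Gamma\cap\beta]$ and an element of~$\ker Q$. By the gluing principle, it suffices to define $h=qQ_\beta\colon G_\beta\to Y$ so that $\|h\|\le3$, $h$ extends $q\widetilde u_\beta$, and $h-g$ maps $G_\beta$ into~$Y_0$.

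If $\beta$ is free and belongs to none of the sets~$\Theta_\alpha$, let $h=g|_{G_\beta}$.

If $\beta\in\Theta_\alpha$, then $\beta$ is the top of exactly one rung $y_{\alpha,n}=e_\beta+x$, and $x\in E[\Gamma\cap\beta]$. Let
\[ h(\lambda\otimes1)=2\eta^{-1}g(\lambda\otimes p_n)-q(\lambda x)\qquad(\lambda\in\Lambda). \]
Then $\|h\|\le2+3\eta\le3$, and (ii) holds for this rung. The vector $v=2\eta^{-1}\lambda\otimes p_n-\lambda\otimes1\in G_\alpha\oplus G_\beta$ satisfies $Qv=\lambda x$, so \eqref{congruence} gives $(h-g)(\lambda\otimes1)=gv-qQv\in Y_0$.

Finally, suppose that $\beta$ is not free. For each $b\in\mathbb B$, the operator
\[ p\mapsto q(b\,u_\beta p)-g(b\otimes p)\qquad(p\in P_\beta) \]
has norm at most~$4\eta$, and it takes its values in $Y_0$ by~\eqref{congruence}. It has finite rank. This is obvious at an extension stage, while at a ladder stage it annihilates all but finitely many of the vectors~$p_n$, by the instances of (ii) already established. Extend it to an operator $h_b\colon Z_\beta\to Y_0$ of norm at most~$8\eta$, and let
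\[ h(b\otimes z)=g(b\otimes z)+h_bz\qquad(b\in\mathbb B,\ z\in Z_\beta). \]
Since $G_\beta=\ell_1(\mathbb B,Z_\beta)$, we have $\|h-g|_{G_\beta}\|\le8\eta$ and $\|h\|\le3$, as required.
\end{proof}

\begin{lemma}\label{schur}
The space $E$ is a Schur space.
\end{lemma}

\begin{proof}
It suffices to consider $E[\Gamma]$, where $\Gamma$ is countable and self-contained. Both $G[\Gamma]$ and $R=G[\Gamma]\cap\ker Q$ are separable Schur spaces. Take $Y_0\supseteq R$ as in Theorem~\ref{BP}, and obtain $Y$ by attaching $Y_0$ to $G[\Gamma]$ along the inclusion map of~$R$. Then $Y$ contains $G[\Gamma]$ and $Y_0$ isometrically, and it is a Schur space because $Y/G[\Gamma]\cong Y_0/R$. By the gluing principle, there is an operator $\rho\colon Y\to E[\Gamma]$ which agrees with $Q$ on $G[\Gamma]$ and vanishes on~$Y_0$.

Apply Lemma~\ref{lifting}, taking $g$ to be $\eta$ times the inclusion map of $G[\Gamma]$ into~$Y$. We obtain $\rho qQ=\rho g=\eta Q$, so that $\rho q=\eta I$. Hence $q$ is an isomorphic embedding of $E[\Gamma]$ into~$Y$.
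\end{proof}

\begin{lemma}\label{compacts}
The operator $\Psi\colon x\mapsto(a_1x,\dots,a_kx)$, $E\to E^k$, is bounded below, and $\K(E)\subseteq\B(E)a_1+\dots+\B(E)a_k$.
\end{lemma}

\begin{proof}
Let $G=G[\cc]$, and let $P\subseteq G$ be the $\ell_1$-sum of the submodules $\Lambda\pt P_\alpha$. We claim that
\begin{equation}\label{compare}
\|Qz\|-2\eta\|z\|\le\dist(z,P)\le2\|Qz\|+2\eta\|z\|\qquad(z\in G).
\end{equation}
The first inequality holds because $\|Q|_P\|\le\eta$ and the distance can be computed using vectors $p\in P$ with $\|p\|\le2\|z\|$.

For the second, let $g\in G^*$ have norm at most one and vanish on~$P$. It suffices to find $f\in E^*$ with $\|f\|\le2$ and $\|fQ-g\|\le2\eta$, and we do so by recursion. Once $f$ is defined on~$E_\alpha$, extend $f\widetilde u_\alpha$ to a functional $h$ on $G_\alpha$ with $\|h\|\le2\eta$, and use the gluing principle to set $fQ_\alpha=g|_{G_\alpha}+h$. This proves~\eqref{compare}.

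Given a unit vector $x\in E$, take $z\in G$ with $Qz=x$ and $\|z\|\le2$. The module $G/P$ has the form $\Lambda\pt W$, where $W$ is the $\ell_1$-sum of the spaces $Z_\alpha/P_\alpha$. Hence \eqref{expansive} and~\eqref{compare} give
\[ 1-4\eta\le\dist(z,P)\le\sum_{i=1}^k\dist(a_iz,P)\le2\sum_{i=1}^k\|a_ix\|+4\eta\sum_{i=1}^k\|a_i\|. \]
By~\eqref{eta}, we have $\sum_i\|a_ix\|\ge1/4$, so $\Psi$ is bounded below.

The extension stages ensure that the inclusion map of each finite-dimensional subspace of $E$ factors through some $\ell_\infty^N$ by operators whose norms have product at most~$2/\eta$. Therefore each finite-rank operator into $E$ has a finite-rank extension to any superspace of its domain, with the norm increased by a factor of at most~$2/\eta$. In particular, $E$ has the bounded approximation property. Each compact operator into $E$ is thus the sum of an absolutely convergent series of finite-rank operators, so it also extends to any superspace.

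Given $K\in\K(E)$, extend $K\Psi^{-1}\colon\Psi(E)\to E$ to an operator $E^k\to E$, with components $S_1,\dots,S_k$. Then $K=S_1a_1+\dots+S_ka_k$.
\end{proof}

Our last lemma is the source of the rigidity of~$E$.

\begin{lemma}\label{rigid}
Let $T\in\B(E)$ and $\epsilon>0$, and let $\mathcal Y$ be an uncountable set of rungs with distinct tops. Then there are $\lambda\in\Lambda$ and an uncountable subset $\mathcal Y'$ of $\mathcal Y$ such that
\[ \|(T-\lambda)(y-y')\|\le\epsilon\qquad(y,y'\in\mathcal Y'). \]
\end{lemma}

\begin{proof}
It suffices to obtain the bound~$4\epsilon$. We construct an increasing chain $(\Gamma_i)_{i<\omega_1}$ of countable subsets of~$\cc$, starting from the empty set and taking unions at limits. Given~$\Gamma_i$, choose $y_i\in\mathcal Y$ with top $\xi_i\notin\Gamma_i$, and let
\[ d_i=\dist\bigl(Ty_i,\ \Lambda y_i+E[\Gamma_i]\bigr). \]
We can write
\begin{equation}\label{decomposition}
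Ty_i=\lambda_iy_i+w_i+Qz_i+r_i,\qquad\|z_i\|\le d_i+\eta\epsilon,\quad\|r_i\|\le\eta\epsilon,
\end{equation}
where $\lambda_i\in\Lambda$, the vector $w_i$ is the image under $Q$ of a finitely supported element of $G[\Gamma_i]$, and $z_i\in G[\cc\setminus\Gamma_i]$ is finitely supported. To do so, choose an approximation to $Ty_i$ which almost attains~$d_i$, lift the difference to $G[\cc]$ almost isometrically, truncate the lift to a finite set of coordinates, and absorb the coordinates belonging to $\Gamma_i$ into~$w_i$. Let $s_i=\supp z_i\cup\{\xi_i\}$ and $\Gamma_{i+1}=\Gamma_i\cup s_i$. The finite sets $s_i$ are pairwise disjoint.

For each non-zero limit ordinal~$i$, we have $w_i\in E[\Gamma_l]$ for some $l<i$. By Fodor's pressing-down lemma, the same $l$ works for uncountably many~$i$. Since $E[\Gamma_l]$ and $\Lambda$ are separable, there are $w\in E$, $\lambda\in\Lambda$ and an uncountable set $I\subseteq\omega_1$ such that
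\[ \|w_i-w\|\le\eta\epsilon\qquad\text{and}\qquad\|\lambda_i-\lambda\|\le\eta\epsilon\qquad(i\in I). \]
If $d_i\le\epsilon$ for uncountably many $i\in I$, then $\|(T-\lambda)y_i-w\|\le(1+5\eta)\epsilon\le2\epsilon$ for these~$i$, and the conclusion follows.

We shall show that the alternative is impossible. In that case we can shrink $I$, keeping it uncountable, so that the sets $s_i$ have the same size and $d\le d_i\le2d$ for $i\in I$, where $d\ge\epsilon$ is fixed. For $i\in I$, choose $f_i\in E^*$ of norm one such that $f_i$ vanishes on $\Lambda y_i+E[\Gamma_i]$ and $f_i(Ty_i)=d_i$. Then
\begin{equation}\label{norming}
|f_i(Qz_i)-d_i|\le\eta d\qquad\text{and}\qquad\|z_i\|\le3d.
\end{equation}
Take $Y\supseteq\ell_1$ as in Theorem~\ref{BP}, let $(\delta_n)$ be the unit vector basis of this copy of~$\ell_1$, and choose a test space $Z$ for $Y$ by Lemma~\ref{test}.

Every uncountable subset of a Euclidean space has a countably infinite subset with no isolated points, so the family $(s_i)_{i\in I}$ contains a crowded sequence. Together with $Z$ and the corresponding rungs, this sequence forms a ladder task, which is carried out at some stage~$\alpha$. Relabel the indices selected at that stage by $n\in\N$, so that $y_{\alpha,n}=y_n$ and $\Omega_\alpha=\bigcup_ns_n$.

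Choose a countable, self-contained set $\Gamma\supseteq\Omega_\alpha\cup\{\alpha\}$ such that $E[\Gamma]$ contains $TQ_\alpha(1\otimes Z)$ and the vectors $w$, $w_n$ and~$r_n$. By~\eqref{ad}, there is a system of tails for $\Gamma$ such that $\Theta_\alpha=\{\xi_n:n\in\N\}$ and $\Theta_\beta\cap\Omega_\alpha=\emptyset$ for $\beta\ne\alpha$. Define a contraction $g\colon G[\Gamma]\to Y$ by
\[ gv=\begin{cases}f_n(Qv)\,\delta_n&\text{for } v\in G_\beta,\ \text{where }\beta\in s_n,\\ 0&\text{for } v\in G_\beta,\ \text{where }\beta\in\Gamma\setminus\Omega_\alpha.\end{cases} \]
It has norm at most $\eta$ on each $\Lambda\pt P_\beta$, because $Q$ does. Let $q$ be the operator given by Lemma~\ref{lifting} with $Y_0=Y$. Since $\alpha\notin\Omega_\alpha$, clause~(ii) of that lemma shows that $q$ vanishes on $\Lambda y_n$ for each~$n$.

We claim that $\|(qQ-g)|_{G_\beta}\|\le8\eta$ for each $\beta\in s_n$. For $\beta\ne\xi_n$, this is Lemma~\ref{lifting}(i). For $\beta=\xi_n$, we use the facts that $q$ and $f_n$ vanish on $\Lambda y_n$ and that $\|y_n-e_{\xi_n}\|\le\eta$. They imply that $qQ$ and $g$ have norms at most $3\eta$ and~$\eta$, respectively, on~$G_\beta$, and the claim follows.

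Combining the claim with \eqref{decomposition} and~\eqref{norming}, we obtain
\begin{align*}
\|qTy_n-qw-d_n\delta_n\|&\le3\|w_n-w\|+3\|r_n\|+8\eta\|z_n\|+|f_n(Qz_n)-d_n|\\
&\le31\eta d\le d/2.
\end{align*}
Consequently $\|qTy_n-qTy_m\|\ge d_n+d_m-d\ge d$ for $n\ne m$. However, the operator $z\mapsto qTQ_\alpha(1\otimes z)$ from $Z$ to $Y$ maps $p_n$ to $\frac\eta2qTy_n$. This contradicts the choice of~$Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{space}]
By Lemmas \ref{schur} and~\ref{compacts}, only clause~(i) remains. For $S\in\B(E)$, let $\chi(S)$ be the infimum of the numbers $\delta>0$ such that the image under $S$ of the unit ball can be covered by countably many balls of radius~$\delta$. Then $\chi$ is a seminorm, dominated by the operator norm, which vanishes precisely on the operators with separable range. By~\eqref{free}, we have $\|\lambda(e_\xi-e_\zeta)\|=2\|\lambda\|$ for distinct free stages $\xi$ and~$\zeta$, and so
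\begin{equation}\label{chi}
\chi(\lambda)=\|\lambda\|\qquad(\lambda\in\Lambda).
\end{equation}
In particular, $\Lambda\cap\K(E)=\{0\}$.

Let $T\in\B(E)$. We begin by finding $\lambda\in\Lambda$ such that $T-\lambda$ has separable range. Fix $\epsilon>0$. By Lemma~\ref{rigid}, there are $\lambda_\epsilon\in\Lambda$ and distinct free stages $(\zeta_i)_{i<\omega_1}$ such that
\begin{equation}\label{reference}
\|(T-\lambda_\epsilon)(e_{\zeta_l}-e_{\zeta_i})\|\le\epsilon\qquad(i,l<\omega_1).
\end{equation}
Let $(x_i)_{i<\omega_1}$ be any family in the unit ball of~$E$. Choose a strictly increasing family $(\xi_i)_{i<\omega_1}$ of free stages such that $E_{\xi_i}$ contains $x_i$, $Tx_i$, $e_{\zeta_i}$ and~$Te_{\zeta_i}$. Apply Lemma~\ref{rigid} successively to the rungs $e_{\xi_i}$, $e_{\xi_i}+\eta x_i$ and $e_{\xi_i}+\eta e_{\zeta_i}$, shrinking the index set each time. We obtain $\mu,\nu,\nu'\in\Lambda$ and indices $i<l$ such that the vectors $e=e_{\xi_l}-e_{\xi_i}$, $x=x_l-x_i$ and $x'=e_{\zeta_l}-e_{\zeta_i}$ satisfy
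\[ \|(T-\mu)e\|\le\epsilon,\qquad\|(T-\nu)(e+\eta x)\|\le\epsilon,\qquad\|(T-\nu')(e+\eta x')\|\le\epsilon. \]
The first two estimates give $\|(\mu-\nu)e+\eta(T-\nu)x\|\le2\epsilon$. This vector belongs to $(\mu-\nu)e_{\xi_l}+E_{\xi_l}$, so $\|\mu-\nu\|\le2\epsilon$ by~\eqref{free}. Hence $\eta\|(T-\nu)x\|\le6\epsilon$, and therefore $\|(T-\mu)x\|\le10\epsilon/\eta$.

In the same way, $\|(T-\mu)x'\|\le10\epsilon/\eta$. By~\eqref{reference}, it follows that
\[ 2\|\mu-\lambda_\epsilon\|=\|(\mu-\lambda_\epsilon)x'\|\le11\epsilon/\eta, \]
and thus $\|(T-\lambda_\epsilon)(x_l-x_i)\|\le21\epsilon/\eta$.

This shows that the image of the unit ball under $T-\lambda_\epsilon$ has no uncountable subset whose mutual distances all exceed $21\epsilon/\eta$, so that $\chi(T-\lambda_\epsilon)\le21\epsilon/\eta$. By~\eqref{chi}, the elements $\lambda_\epsilon$ converge to some $\lambda\in\Lambda$ as $\epsilon\to0$, and $\chi(T-\lambda)=0$.

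Next, we show that $S=T-\lambda$ is compact. The closure $Y$ of its range is a separable Schur space by Lemma~\ref{schur}; choose a test space $Z$ for $Y$ by Lemma~\ref{test}. Assume that there are $\delta>0$ and a sequence $(x_n)$ in the unit ball of $E$ such that $\|Sx_n-Sx_m\|\ge\delta$ for $n\ne m$.

There are uncountably many free stages $\xi$ such that $E_\xi$ contains every~$x_n$. Since $Y$ is separable, we can select uncountably many of them for which the vectors $Se_\xi$ have mutual distances at most $\eta\delta/2$. From these, choose a sequence $(\xi_n)$ such that $(\{\xi_n\})_{n\in\N}$ is crowded. The rungs $y_n=e_{\xi_n}+\eta x_n$ satisfy
\[ \|Sy_n-Sy_m\|\ge\eta\delta/2\qquad(n\ne m), \]
and together with $Z$ they define a ladder task. If it is carried out at stage~$\alpha$, then the operator $z\mapsto SQ_\alpha(1\otimes z)$ from $Z$ to $Y$ maps $(p_n)$ to a sequence with no convergent subsequence. This contradicts the choice of~$Z$, so $T\in\Lambda+\K(E)$.
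\end{proof}

\section{The maximal left ideals of $\B(E)$: the proof of Theorem~\ref{precise}}\label{secfinal}

\begin{proof}[Proof of Theorem~\ref{precise}]
Take $\Lambda$ and $a_1,\dots,a_5$ as in Theorem~\ref{algebra}, let $J$ be the radical of~$\Lambda$, and let $E$ be the space given by Theorem~\ref{space}. Then $\B(E)/\K(E)\cong\Lambda$, so $\M=J\oplus\K(E)$ is an ideal of codimension one in~$\B(E)$.

(i). The invertible elements of $\Lambda$ are those outside~$J$. By Atkinson's theorem, the Fredholm operators on $E$ are therefore those outside~$\M$. An ideal which contains a Fredholm operator contains a finite-rank perturbation of the identity. Being non-zero, it also contains every finite-rank operator, so it is not proper. Hence $\M$ contains every proper ideal.

(ii). We have $a_1,\dots,a_5\in\M$. The left ideal that these operators generate contains $J$ by Theorem~\ref{algebra} and $\K(E)$ by Theorem~\ref{space}(ii), so it is equal to~$\M$.

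(iii). By \cite[Theorem~1.1]{DKKKL}, a maximal left ideal $\mathscr L$ of $\B(E)$ which is not fixed contains every finite-rank operator. Since $\mathscr L$ is closed and $E$ has the approximation property (see the proof of Lemma~\ref{compacts}), we have $\K(E)\subseteq\mathscr L$. The image of $\mathscr L$ in $\Lambda$ is then a maximal left ideal, so it is equal to~$J$, and thus $\mathscr L=\M$.
\end{proof}

Since fixed maximal left ideals are singly generated, Theorem~\ref{main} follows.

\begin{remark}
The ideal $\M$ is not singly generated as a left ideal. Indeed, if $\M=\B(E)S$, then every rank-one operator is a left multiple of~$S$, so $S^*$ is surjective and $S$ is bounded below. The essential spectral radius of $S$ is then positive, whereas every element of $\M$ is quasinilpotent modulo~$\K(E)$.
\end{remark}

\begin{remark}
The algebra $\Lambda$ is separable, but our control of the operators on $E$ depends on uncountable families of vectors. We do not know whether there is a separable Banach space with the property in Theorem~\ref{main}. Nor do we know whether there is an infinite-dimensional Banach space $E$ such that every maximal left ideal of $\B(E)$ is singly generated.
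\end{remark}

\end{document}
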